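# Hypergraph Minimum Cut in Near-Linear Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a Monte Carlo algorithm that finds an exact minimum cut of a hypergraph of size $p$ and total integer weight $W$ in time $p\log^{O(1)}(pW)$. The bound does not depend on the rank. The best previous bound was $p^{1+o(1)}$, obtained through general maximum flow. We also give a deterministic reduction to $O(\log^2 n)$ maximum flows, and hence a deterministic $p^{1+o(1)}$-time algorithm for every rank.

## 1. Introduction

Let $H=(V,E,w)$ be a hypergraph with $n$ vertices, positive integer weights of total $W$, size $p=\sum_e|e|$ and rank $r=\max_e|e|$. A *cut* is a nonempty proper subset of $V$. Its value is the weight of the hyperedges meeting both it and its complement. The *connectivity* $\lambda$ is the minimum value of a cut. Unless stated otherwise, "minimum cut" means global minimum cut.

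### Previous results

For simple unweighted hypergraphs, Beideman, Chandrasekaran, Mukhopadhyay and Nanongkai [BCMN] gave a randomized algorithm with running time
$$\hat O_r\Big(p+\min\big\{\lambda^{\frac{r-3}{r-1}}n^2,\ n^r/\lambda^{\frac r{r-1}},\ \lambda^{\frac{5r-7}{4r-4}}n^{7/4}\big\}\Big),$$
where $\hat O_r$ hides subpolynomial factors and a function of $r$.

This bound has been superseded. Chekuri and Quanrud [CQ] and Mukhopadhyay and Nanongkai [MN21] gave randomized reductions to polylogarithmically many maximum flows. With the flow algorithm of [CKL+], these give time $p^{1+o(1)}$ for every rank and polynomially bounded weights. To my knowledge this is the best known bound. Its overhead is superpolylogarithmic, and near-linear-time maximum flow remains open [KMPS].

The best deterministic bounds I know of are:

- $O(np+n^2\log n)$ for weighted hypergraphs [KW, MW, Que];
- $O(p+\lambda n^2)$ for unweighted hypergraphs [CX];
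- $\hat O_r(p+\min\{\lambda n^2,\ \lambda^{(r-3)/(r-1)}n^2+n^r/\lambda\})$ for simple hypergraphs [BCMN].

Near-linear time was known for graphs [Kar, HLRW], and hence for rank 3, whose cut functions are graph cut functions.

### New results

**Theorem 1.** There is a randomized algorithm that finds a minimum cut of $H$ with high probability in time $p\log^{O(1)}(pW)$. The exponent is an absolute constant, and there is no restriction on the rank.

**Corollary 2.** A minimum cut of a connected unweighted hypergraph, simple or not, can be found with high probability in time $O(p)+\lambda n\log^{O(1)}(\lambda n)$.

**Theorem 3.** A minimum cut of $H$ can be found deterministically with $O(\log^2 n)$ maximum-flow computations on directed networks with $O(p)$ arcs, plus $O(p\log^2 n)$ time. For polynomially bounded weights this takes deterministic time $p^{1+o(1)}$.

The exponent in Theorem 1 is large, and I have not tried to optimize it. Theorem 1 uses no fast maximum-flow algorithm: every flow it computes consists of polylogarithmically many augmenting paths.

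### Outline and credit

Section 3 finds a minimum cut $S$ given two vertices that it separates. Random flow paths order the vertices so that one of two things happens. Either $S$ is a union of prefixes of two known sequences, or we can remove half the weight of its boundary and recurse. Section 4 finds vertex sets of near-linear total volume, one of which contains $S$. Section 5 combines the two. Section 6 proves Theorem 3 independently of Sections 3–5.

The following ideas are borrowed.

- Uniform sampling is used as in [Kar]. Lemma 4 rests on the unreliability bound of Cen, Li and Panigrahi [CLP], which we reprove.
- Lemma 5 is the usual Borůvka argument, and Lemma 7 is a tree partition in the style of [Fre].
- Lemma 6 is the monotone divide and conquer used for 2-respecting cuts [MN20].
- Local augmenting searches with random stopping come from [FNY+].
- Section 6 uses the isolating-cut framework of Li and Panigrahi [LP], with Lemma 12 replacing expander decomposition. Terminal reduction also appears in cut-query algorithms for graphs [ASW, Lee].

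## 2. Preliminaries

Assume that $H$ is connected and all hyperedges have at least two vertices, so $2\le n\le p$. Parallel hyperedges are allowed. Machine words have $O(\log (pW))$ bits.

A hyperedge *crosses* $X$ if it meets both $X$ and its complement. In a hypergraph $J$, the set of such hyperedges is $\delta_J(X)$, and their weight is $d_J(X)$. The function $d=d_J$ is symmetric and submodular, so
$$d(X)+d(Y)\ge d(X\cap Y)+d(X\cup Y),\qquad d(X)+d(Y)\ge d(X\setminus Y)+d(Y\setminus X).\tag{1}$$
Degrees are unweighted, and $\operatorname{vol}(X)=\sum_{v\in X}\deg v$.

**Restriction.** Let $A,I,B$ partition $V(J)$. Obtain $J\langle A,I,B\rangle$ by contracting $A$ to $s$ and $B$ to $t$, then discarding singleton hyperedges and hyperedges containing both $s$ and $t$. Its size is at most $2\operatorname{vol}(I)$. We call the vertices of $I$ *free*.

The *offset* is the weight of the hyperedges meeting both $A$ and $B$. Each $s$–$t$ cut loses exactly the offset, and every other cut loses at most the offset. So a minimum cut $S$ of $J$ with $A\subseteq S\subseteq A\cup I$ remains a minimum cut.

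**Flows.** A *path* is a sequence $v_0,e_1,v_1,\dots,e_m,v_m$ with distinct $e_i\supseteq\{v_{i-1},v_i\}$. We compute flows in Lawler's network [Law]. It has an arc $e^-\to e^+$ of capacity $w_e$ for each hyperedge, and infinite arcs $v\to e^-$ and $e^+\to v$ for $v\in e$. With unit weights, an integral flow of value $f$ yields $f$ hyperedge-disjoint paths.

**Two results of Chekuri and Xu [CX].**

- A number $\Lambda$ with $\lambda\le\Lambda\le3\lambda$ can be computed deterministically in time $O(p\log n+n\log^2n)$, or $O(p)$ if $H$ is unweighted.
- For unweighted $H$ and an integer $K$, one can compute in time $O(p)$ an unweighted $H'$ on $V$ of size $O(Kn)$ with $\min\{K,d_H(X)\}\le d_{H'}(X)\le d_H(X)$ for all $X$.

**Parameters.** Let $L=\max\{L_0,\lceil\log_2(pW)\rceil\}$, where $L_0$ is a sufficiently large constant. Put
$$h=L^2,\qquad \gamma=L^{-4},\qquad M=L^{10},\qquad \varepsilon=L^{-12},\qquad k=L^{26}.$$
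The notation $\tilde O$ hides $L^{O(1)}$. A probability is *negligible* if it is $e^{-\Omega(L^2)}$. Such bounds survive a union bound over $2^{O(L)}$ events. Every weighted hypergraph in Sections 2–5 has at most $n$ vertices and total weight at most $W$.

An *$(a,\Lambda)$-sample* of $J$ contains, independently for each $e$, a Poisson number of unit-weight *copies* of $e$ with mean $a\min\{1,w_e/\Lambda\}$. We always have $a\le k$. Such a variable can be generated in time $\tilde O(1)$, up to negligible total variation distance, by a procedure that never returns more than $2k$. We therefore use exact Poisson variables when analyzing correctness, and the bound of $2k$ copies when analyzing time.

**Lemma 4 (sampling).** Let $J$ have connectivity $\mu\in[\Lambda/3,\Lambda]$ and a minimum cut $S$. Let $G$ be a $(k,\Lambda)$-sample and $\kappa=k\mu/\Lambda$. Except with negligible probability, every cut of $G$ has value at least $(1-\varepsilon)\kappa$, and $d_G(S)\le(1+\varepsilon)\kappa$.

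*Proof.* Capping the weights at $\Lambda$ changes neither the connectivity nor $d(S)$. The upper bound is a Chernoff bound, since $\varepsilon^2\kappa\ge L^2/3$.

For the lower bound, let the copies arrive as Poisson processes during $[0,1]$. Let $a$ be the current number of components and $\Phi=a(a-1)$. A copy meeting $j\ge2$ components changes $\Phi$ to
$$(a-j+1)(a-j)\le(1-j/a)\Phi.$$
While $a\ge2$, each component is crossed at total rate at least $\kappa$. Hence the sum of $j$ times the arrival rate, over hyperedges with $j\ge2$, is at least $a\kappa$. So $\Phi$ has drift at most $-\kappa\Phi$, and at time $\varepsilon$ the sample is disconnected with probability at most $n^2e^{-\varepsilon\kappa}$.

Suppose $G$ has a cut with at most $(1-\varepsilon)\kappa$ copies. With conditional probability at least $(1-\varepsilon)^{(1-\varepsilon)\kappa}$, none of them has arrived by time $\varepsilon$. Such a cut therefore exists with probability at most
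$$n^2e^{-\varepsilon\kappa}(1-\varepsilon)^{-(1-\varepsilon)\kappa}\le n^2e^{-\varepsilon^2\kappa/2}.\qquad∎$$

**Lemma 5 (merging).** Fix a family of *bad* sets that is closed under taking nonempty subsets. A partition of at most $n$ elements is coarsened in rounds. Suppose that in each round, conditionally on the past, each bad part is merged with another part with probability at least $q$. Then after $j$ rounds a bad part exists with probability at most $n(1-q/2)^j$.

*Proof.* A bad part after a round is either an unmerged bad part or a union of at least two bad parts. So the expected number of bad parts is multiplied by at most $1-q/2$ in each round. ∎

**Lemma 6 (two sequences).** Suppose $V(J)\setminus\{s,t\}$ is partitioned into a sequence of red sets and a sequence of blue sets. In near-linear time we can minimize $d_J$ over the sets consisting of $s$, a red prefix and a blue prefix.

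*Proof.* Let there be $a$ red sets and put $i=\lceil a/2\rceil$. One sweep through the blue sequence finds the best set $X$ with exactly $i$ red sets. If $a=0$ we are done.

Let $Y$ be optimal overall. If $Y$ has fewer than $i$ red sets, then $d(X\cup Y)\ge d(X)$, so $X\cap Y$ is optimal by (1). Otherwise $d(X\cap Y)\ge d(X)$, so $X\cup Y$ is optimal.

It thus suffices to recurse on two restrictions. In the first, the free sets are those in $X$ other than the $i$th red set. In the second, they are the sets outside $X$. The two restrictions have disjoint free vertices, and each has at most $a/2$ red sets. There are $O(\log n)$ levels, each of linear total size. ∎

**Lemma 7 (pieces).** Given a forest with node weights in $[0,\nu]$, we can find in linear time edge-disjoint subtrees, called *pieces*, and assign each node to one piece containing it, so that the following holds. A tree of weight at most $\nu$ is a single piece. Every other piece has assigned weight in $(\nu,3\nu]$.

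*Proof.* Process each tree of weight above $\nu$ bottom-up. A node $x$ receives from each child a *remainder*: a subtree containing the child, with unassigned weight at most $\nu$. Extend each remainder by its edge to $x$, and treat $x$ with its own weight as one more item.

Accumulate the items, and output their union as a piece whenever its weight exceeds $\nu$. Each such piece has weight at most $2\nu$. What is left, together with the node $x$, is the remainder of $x$. The root's remainder contains the node at which the last piece was output, so we add it to that piece. ∎

Two pieces share at most one node, because they are edge-disjoint subtrees of a forest.

## 3. A minimum cut separating two given vertices

**Proposition 8.** Given a hypergraph $J$ of size $p_J$ and vertices $s\ne t$, we can compute an $s$–$t$ cut in time $\tilde O(p_J+|V(J)|)$. If some minimum cut of $J$ separates $s$ from $t$, the output is a minimum cut with probability $1-O(1/L)$.

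This follows by iterating the next lemma.

**Lemma 9.** Let $J$ be connected, with connectivity $\mu$. In time $\tilde O(p_J)$ we can compute

- an $s$–$t$ cut, called the *candidate*;
- an ordering of $V(J)$ from $s$ to $t$;
- disjoint intervals of this ordering that avoid $s$ and $t$, called *windows*.

For a window $I$, let $A_I$ and $B_I$ be the sets of vertices before and after it. Let $S$ be a fixed minimum cut with $s\in S$ and $t\notin S$. With probability $1-O(L^{-2})$, either the candidate is a minimum cut, or some window satisfies $A_I\subseteq S\subseteq A_I\cup I$ and $J\langle A_I,I,B_I\rangle$ has offset at least $\mu/2$.

*Proof of Proposition 8.* If $J$ is disconnected, return the component of $s$, or $\{s\}$ if that component contains $t$. Otherwise apply Lemma 9, recurse on $J\langle A_I,I,B_I\rangle$ for every window, and return the best cut found. Calls at depth $L$ do not recurse.

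The restrictions and their offsets can all be computed in near-linear time from the first and last vertex of each hyperedge, using prefix sums. We compare the returned values after adding offsets, and expand only the best cut. At each depth the free vertex sets are disjoint, and degrees of free vertices never increase. This gives the time bound.

For correctness, follow the single chain of calls given by the successful windows. At each step $S$ remains a minimum cut and its value at least halves. The value is an integer below $2^L$, so within $L$ steps either a candidate is optimal or the value is zero. A union bound over the chain finishes the proof. ∎

The rest of this section proves Lemma 9. The set $S$ is used only in the analysis.

### 3.1 Random paths

Compute $\Lambda\in[\mu,3\mu]$ by [CX], and let $\kappa=k\mu/\Lambda\in[k/3,k]$.

A *trial* draws a fresh $(k,\Lambda)$-sample $G$ of $J$. By augmenting paths it finds a maximum family of copy-disjoint $s$–$t$ paths, stopping if it reaches $2k$. If there is no path, it returns one fixed $s$–$t$ path of $J$. A trial takes time $\tilde O(p_J)$. A *random path* is a uniformly chosen path from a fresh trial.

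Call a trial *regular* if the conclusion of Lemma 4 holds. Call a path *clean* if exactly one of its hyperedges crosses $S$. In a regular trial the number $f$ of paths satisfies
$$(1-\varepsilon)\kappa\le f\le d_G(S)\le(1+\varepsilon)\kappa.$$
Hence at most $2\varepsilon\kappa$ paths are unclean, and
$$\text{at most }4\varepsilon\kappa\text{ copies in }\delta_G(S)\text{ lie on no clean path.}\tag{2}$$
Any set $F$ of hyperedges has at most $kw(F)/\Lambda$ copies in expectation. Since irregular trials have negligible probability, a random path $P$ satisfies
$$\Pr[P\text{ is unclean}]\le4\varepsilon,\qquad \Pr[P\text{ uses a hyperedge of }F]\le\varepsilon+\frac{w(F)}{(1-\varepsilon)\mu}.\tag{3}$$

Extend each path $e_1,\dots,e_m$ by dummy members $e_0=\{s\}$ and $e_{m+1}=\{t\}$. For a clean path $P$, let $\ell_P$ be the index of its crossing hyperedge. All earlier members lie inside $S$, and all later members are disjoint from $S$.

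For a vertex set $C$ define
$$\tau_P(C)=\min\big\{2,\ |\{i:e_i\cap C\ne\emptyset\}|\big\}.$$
Call $C$ *visible* if $\mathbb E\,\tau_P(C)\ge1-\gamma$ for a random path $P$. Supersets of visible sets are visible, and $\{s\}$ is visible.

### 3.2 A partition into visible parts

Start from the partition into singletons, and perform $M$ rounds of the following.

1. Run a trial on $J$ itself, with no contractions.
2. Call a copy *protected* if it lies on one of the paths and no current part meets this copy together with both an earlier and a later member of that path.
3. Select each unprotected copy of the sample independently with probability $1/k$. For each selected copy, merge all the parts it meets.

**Claim.** With probability $1-O(L^{-2})$, every final part is visible and lies on one side of $S$.

*Proof.* Suppose all current parts lie on one side of $S$. Then the crossing copy of each clean path is protected. By (2), the round selects a copy crossing $S$ with probability $O(\varepsilon)$. Over all rounds this sums to $O(\varepsilon M)=O(L^{-2})$.

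Now fix a current part $C$ that is not visible. Let $\bar\tau$ be the average of $\tau_P(C)$ over the paths of the trial. Then $\mathbb E\bar\tau<1-\gamma$, so Markov's inequality gives $\Pr[\bar\tau\le1-\gamma/2]\ge\gamma/2$. With probability at least $\gamma/4$, this event holds and the trial is regular.

On each path, a protected copy meeting $C$ must be the first or the last member meeting $C$. So at most $f\bar\tau$ protected copies meet $C$. The number of unprotected copies crossing $C$ is then at least
$$(1-\varepsilon)\kappa-(1+\varepsilon)(1-\gamma/2)\kappa\ge\gamma k/12.$$
One of them is selected with probability at least $\gamma/24$. Apply Lemma 5 with $q=\gamma^2/96$, noting that $\gamma^2M=L^2$. ∎

If $s$ and $t$ end in the same part, return the candidate $\{s\}$ and no windows. From now on, condition on a partition satisfying the claim. Call its parts *inside* or *outside* according to their side of $S$.

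### 3.3 Ordering the parts

Suppose a path $P$ meets a part $y$, and let $e_i$ be the first member that does. Define the *position* of $y$ by
$$\pi_P(y)=\begin{cases}i&\text{if }\tau_P(y)=1,\\ i+\tfrac12&\text{if }\tau_P(y)=2.\end{cases}$$
If $P$ is clean, then
$$\pi_P(y)\le\ell_P\ \text{ for inside }y,\qquad \pi_P(y)\ge\ell_P\ \text{ for outside }y.\tag{4}$$

Draw independent random paths $P_1,\dots,P_M$. For a part $y$, put
$$N(y)=\{i:\tau_{P_i}(y)=0\},\qquad D(y)=\{i:\tau_{P_i}(y)=2\},\qquad g=2\gamma M.$$
We have $\sum_i\tau_{P_i}(y)=M+|D(y)|-|N(y)|$. By (3), visibility and Hoeffding's inequality, with probability $1-O(L^{-2})$ all $M$ paths are clean and
$$|N(y)|\le|D(y)|+g\quad\text{for every part }y.\tag{5}$$
We analyze outcomes in which this holds.

Form a digraph on the parts with an arc $y\to x$ whenever some $P_i$ meets both and $\pi_{P_i}(y)<\pi_{P_i}(x)$. Order its strong components topologically, and order the parts within each component arbitrarily. Then move the part of $s$ to the front and the part of $t$ to the end. Listing the parts in this order, with $s$ first and $t$ last, gives the vertex ordering.

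This takes time $\tilde O(p_J)$. The reachability contributed by $P_i$ can be represented by an auxiliary directed path with one node between each pair of consecutive positions.

By (4), no arc leads from an outside part to an inside part. Therefore:
$$\text{if an inside part }y\text{ has an arc to an outside part }x,\text{ then }y\text{ precedes }x.\tag{6}$$

**The candidate.** Color the first part red. Give each subsequent part $y'$ the color of its predecessor $y$ if $|D(y)\cap D(y')|>2g$, and the other color (red or blue) otherwise. Contract the parts of $s$ and $t$, and apply Lemma 6 to the two color sequences.

**The windows.** Choose $h$ of the $M$ paths uniformly without replacement, and call them *anchors*. For an anchor $Q$ and a part $y$, define
$$\operatorname{hi}_Q(y)=\max_{x\le y}\pi_Q(x),\qquad \operatorname{lo}_Q(y)=\min_{x\ge y}\pi_Q(x),$$
where $x$ ranges over the parts met by $Q$ and $\le$ is our order.

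A *window* is a nonempty set of the form
$$\{y:\operatorname{hi}_Q(y)=\operatorname{lo}_Q(y)=j_Q\text{ for every anchor }Q\},$$
where the $j_Q$ are integers. Both functions are nondecreasing, so the windows are disjoint intervals. The first part has $\operatorname{hi}_Q=1/2$ and the last has nonintegral $\operatorname{lo}_Q$, so the windows avoid $s$ and $t$.

This completes the algorithm of Lemma 9.

### 3.4 Analysis of the order

If $S$ is a prefix of the order, the candidate is optimal. Otherwise let $x_0$ be the first outside part and $y_0$ the last inside part, so $x_0<y_0$. Call $[x_0,y_0]$ the *mixed interval*.

Suppose an outside part $x$ precedes an inside part $y$. By (4) and (6), every $P_i$ meeting both has
$$\pi_{P_i}(x)=\pi_{P_i}(y)=\ell_{P_i}.\tag{7}$$
In particular, $D(x)\subseteq N(y)$ and $D(y)\subseteq N(x)$.

For an inside part $y$ of the mixed interval, this and (5) give
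$$D(y)\subseteq N(x_0),\qquad |D(y)|\ge|N(y)|-g\ge|D(x_0)|-g\ge|N(x_0)|-2g.\tag{8}$$
Symmetrically, an outside part $x$ of the mixed interval satisfies
$$D(x)\subseteq N(y_0),\qquad |D(x)|\ge|N(y_0)|-2g.\tag{9}$$
Since $D(y_0)$ and $N(y_0)$ are disjoint, (8) implies $|N(x_0)\cap N(y_0)|\le2g$. Also $|N(x_0)|\le|D(x_0)|+g\le|N(y_0)|+g$, and symmetrically. So $|N(x_0)|$ and $|N(y_0)|$ differ by at most $g$.

**Case 1: both $|N(x_0)|$ and $|N(y_0)|$ exceed $6g$.**

Take two parts of the mixed interval. By (8) and (9), their $D$-sets share more than $2g$ indices if the parts are on the same side of $S$, and at most $2g$ otherwise. Within the mixed interval, the two colors are therefore exactly the two sides.

Thus $S$ consists of the parts of $y_0$'s color up to $y_0$, together with the parts of the other color before $x_0$. Lemma 6 considers this set, so the candidate is optimal.

**Case 2: otherwise.**

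Now $|N(x_0)\cup N(y_0)|\le13g=26\gamma M$. With probability at least $1-26\gamma h=1-O(L^{-2})$, every anchor meets both $x_0$ and $y_0$. Assume this.

For an anchor $Q$, (7) gives $\pi_Q(x_0)=\pi_Q(y_0)=\ell_Q$. A part with position below $\ell_Q$ is inside and has an arc to $x_0$, so by (6) it precedes $x_0$. Similarly, a part with position above $\ell_Q$ follows $y_0$. Hence $\operatorname{hi}_Q=\operatorname{lo}_Q=\ell_Q$ throughout the mixed interval.

The mixed interval therefore lies in the window $I$ defined by $j_Q=\ell_Q$. It follows that
$$A_I\subseteq S\subseteq A_I\cup I.$$
It remains to show that the offset is at least $\mu/2$.

Say that a path $P$ *decides* a part $y$ if $P$ is clean, meets $y$, and has $\pi_P(y)\ne\ell_P$. A part $y$ met by an anchor $Q$ satisfies $\operatorname{lo}_Q(y)\le\pi_Q(y)\le\operatorname{hi}_Q(y)$. So **no part of $I$ is decided by an anchor**.

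Call a part *popular* if, with probability at least $0.9$, a random path is clean and its crossing hyperedge meets the part. Let $y$ be unpopular. Let $\zeta$ be the probability that a random path decides $y$, and let $q_j=\Pr[\tau_P(y)=j]$.

Visibility gives $q_0\le q_2+\gamma$. A clean path with $\tau_P(y)=2$ decides $y$, so $q_2\le\zeta+4\varepsilon$. A clean path whose crossing hyperedge misses $y$ either misses $y$ altogether or decides it. Therefore
$$0.1<4\varepsilon+q_0+\zeta\le8\varepsilon+\gamma+2\zeta,$$
and so $\zeta\ge0.04$.

The *entry* of a clean path is the part containing $v_{\ell_P-1}$, and its *exit* is the part containing $v_{\ell_P}$. The entry is inside and the exit is outside. Both are met twice, so the path decides both.

Conditioned only on the partition, the anchors are $h$ independent random paths. Hence the following statements fail with negligible probability, and we add them to our union bound.

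- **(a)** Every unpopular part is decided by some anchor.
- **(b)** If a random path is clean with a popular entry with probability at least $0.1$, then some anchor is clean with a popular entry. The same holds for exits.

Now fix the outcome of the algorithm, and let $P$ be a fresh random path. We claim that, with probability at least $0.89$, $P$ is clean and its crossing hyperedge meets $A_I$.

- Suppose the hypothesis of (b) holds. The popular entry of an anchor is inside and is not in $I$, so it lies in $A_I$. Its popularity gives the claim.
- Otherwise, with probability at least $0.9-4\varepsilon$, the path $P$ is clean with an unpopular entry. By (a), this entry is not in $I$, so it lies in $A_I$. The crossing hyperedge meets it.

The same argument with exits applies to $B_I$. So with probability at least $0.78$, $P$ uses a hyperedge meeting both $A_I$ and $B_I$. By (3), these hyperedges have weight at least
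$$(0.78-\varepsilon)(1-\varepsilon)\mu\ge\mu/2.$$
This proves Lemma 9. ∎

## 4. Locating a minimum cut

In this section, degrees and volumes refer to $H$. Fix a vertex $z$, and let $S$ be inclusion-minimal among the minimum cuts of $H$ that avoid $z$. Call a hyperedge or copy *inner* if it is contained in $S$.

**Proposition 10.** In expected time $\tilde O(p)$ we can output pairs $(u,X)$ with $u\in X\subseteq V$, such that the sets $X$ have expected total volume $\tilde O(p)$. With probability $1-O(1/L)$, some pair satisfies $u\in S\subseteq X$.

The algorithm will delete hyperedges that cannot be inner. We first show that $S$ stays at least as cheap as all its nonempty subsets under such deletions.

Let $J$ be a subhypergraph of $H$ containing all inner hyperedges. For nonempty $A\subseteq S$, let $\operatorname{in}(A)$ be the weight of the inner hyperedges crossing $A$. Let $\operatorname{miss}_J(A)$ be the weight of the hyperedges of $\delta_J(S)$ disjoint from $A$. Then
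$$d_J(A)-d_J(S)=\operatorname{in}(A)-\operatorname{miss}_J(A)\ge\operatorname{in}(A)-\operatorname{miss}_H(A)=d_H(A)-d_H(S)\ge0.\tag{10}$$
For $A\ne S$ the last inequality is strict, by minimality. So $\operatorname{in}(A)>0$, and the inner hyperedges connect $S$.

### 4.1 The algorithm

Do the following for each power of two $\nu$ with $1\le\nu<2p$. Put $\beta=13h^2\nu$. Let $V_\nu$ be the set of vertices of degree at most $\nu$. Initially $J$ has vertex set $V_\nu$ and all hyperedges of $H$ contained in it.

Run one phase for each $\Lambda=2^L,2^{L-1},\dots,1$. After the last phase, output every component of $J$, paired with one of its vertices.

A phase has five steps.

**Step 1: sample.** Draw a $(k,\Lambda)$-sample $G$ of $J$. *Mark* each copy independently with probability $h/k$. The marked and unmarked copies form independent $(h,\Lambda)$- and $(k-h,\Lambda)$-samples.

**Step 2: form cells.** Choose $i^*$ uniformly from $\{1,\dots,2h^2\}$. Initially all marked copies are *active*. For $i=1,\dots,i^*$, do the following.

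- By a fixed rule, take a spanning forest of the bipartite incidence graph between $V_\nu$ and the active copies.
- Apply Lemma 7, with weight $\deg v$ on each vertex $v$ and weight zero on copies.
- Call a copy *overloaded* if it lies in more than $2h$ pieces. If $i<i^*$, deactivate all overloaded copies.

Keep the pieces of the last iteration. The *cell* of a piece is the set of vertices assigned to it. The cells partition $V_\nu$, and each has volume at most $3\nu$.

**Step 3: attach cells to copies.** Call a hyperedge of $J$ *wide* if the cells it meets have total volume above $\beta$. For a copy $e$ in $G$, let $R(e)$ be the union of

- the cells meeting $e$, if its hyperedge is not wide;
- the cells of the pieces containing $e$, if $e$ is active and not overloaded.

Then $\operatorname{vol}R(e)\le\beta+6h\nu\le2\beta$.

**Step 4: run local flows.** Draw $\lceil hp/\nu\rceil$ independent *seeds* from $V$, with probabilities proportional to degree. For each seed $u\in V_\nu$, do the following.

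- Make each $v\in V_\nu\setminus\{u\}$ a *terminal* independently with probability $\deg v/(h\nu)$. Toss this coin only when a search for this seed first reaches $v$.
- Ignoring the marks, compute a maximum flow in $G$ from $u$ to the terminals by augmenting paths. Each search stops at the first terminal it reaches. Discard the seed if the flow value reaches $2k$.
- Otherwise let $f$ be the flow value, and let $Z$ be the set of vertices reached by the final, unsuccessful search. Then $d_G(Z)=f$. Decompose the flow into $f$ paths. Each contains exactly one copy of $\delta_G(Z)$.
- On each path, start at that copy and take the longest run of consecutive copies $e$ for which $\bigcup R(e)$ has volume at most $5\beta$.
- Output $(u,X)$, where $X$ is the union of $Z$ and all the sets $R(e)$ on these runs.

**Step 5: delete.** Remove the wide hyperedges from $J$.

### 4.2 Running time

Steps 1, 2, 3 and 5 take time $\tilde O(p)$, with each $R(e)$ stored as a list of cells.

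Fix a seed, and let $Y$ be the total degree of the vertices whose coins are tossed. The expected number of successful tosses is $\mathbb EY/(h\nu)$. At most $2k$ tosses succeed, so $\mathbb EY\le2kh\nu$.

We store only residual arcs of positive capacity. A search then scans only incidences of $u$ and of vertices whose coins have been tossed, plus a constant number of arcs for each copy incident to them. It costs $O(k(\nu+Y))$. This also bounds the length of each path.

On one run, the accepted copies of non-wide hyperedges lie in a set of volume at most $5\beta$, so their total size is $O(k\beta)$. The first rejected copy has a list of $O(\beta)$ cells. All remaining work costs $O(h)$ per copy. Finally, $\operatorname{vol}(X)\le\nu+Y+10k\beta$.

Each seed thus contributes $\tilde O(\nu)$ expected time and volume, and each phase contributes $\tilde O(p)$. There are $O(L^2)$ phases in total.

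### 4.3 Correctness

Fix the value of $\nu$ with $\nu/2<\operatorname{vol}(S)\le\nu$. Then $S\subseteq V_\nu$.

**Lemma 11.** Suppose that at the start of a phase, $J$ contains all inner hyperedges and $d_J(S)\le\Lambda$. Let $J'$ be the hypergraph after the phase. With probability $1-O(L^{-2})$, both of the following hold:

1. $J'$ contains all inner hyperedges.
2. Either $d_{J'}(S)\le\Lambda/2$, or the phase outputs a pair with $u\in S\subseteq X$.

This implies Proposition 10. The hypothesis holds in the first phase. With probability $1-O(1/L)$, either some phase outputs the required pair, or at the end $J$ contains all inner hyperedges and $d_J(S)\le1/2$. In the latter case $d_J(S)=0$, so $S$ is a component of $J$ and is output.

*Proof of Lemma 11.* We list several events and take a union bound over their failures.

**The cells near $S$ have small total volume.** Except with negligible probability, at most $2h$ marked copies cross $S$.

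Suppose that in some iteration an inner copy $e$ lies in several pieces. None of them is a whole tree, so each has assigned volume above $\nu$ and contains a vertex outside $S$. Being connected, each contains a copy crossing $S$. These copies are distinct, since the pieces share only $e$. Hence an inner copy is never overloaded, and never deactivated.

Imagine running all $2h^2$ iterations. Overloaded copies are deactivated, so at most $2h$ iterations have an overloaded copy crossing $S$. Thus, with probability at least $1-1/h$, the final pieces satisfy:
$$\text{no copy meeting }S\text{ is overloaded.}\tag{11}$$

In that case at most $4h^2$ pieces contain a copy crossing $S$. Let $S^*$ be the union of $S$ and their cells. Then $\operatorname{vol}(S^*)\le\nu+12h^2\nu\le\beta$.

A piece containing a vertex of $S$ or an inner copy either contains a copy crossing $S$ or has all its vertices in $S$. Either way its cell lies in $S^*$. So no inner hyperedge is wide, which proves statement 1. Moreover,
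$$R(e)\subseteq S^*\quad\text{for every inner copy }e.\tag{12}$$

If $d_J(S)\le\Lambda/2$, statement 2 is immediate. Assume from now on that $d_J(S)>\Lambda/2$.

**Components inside $S$ meet many boundary copies.** An *inner component* is a component of the hypergraph on $S$ formed by the marked inner copies.

Call a nonempty $A\subseteq S$ bad if $\operatorname{miss}_J(A)>\Lambda/4$. Nonempty subsets of bad sets are bad. By (10), a bad set has $\operatorname{in}(A)>\Lambda/4$. So a $(1,\Lambda)$-sample contains an inner copy crossing it with probability at least $1-e^{-1/4}$. The marked copies are distributed as a union of $h$ independent such samples. By Lemma 5, except with negligible probability, no inner component is bad.

Condition on the marked sample and on $i^*$. These determine $J'$ and the inner components. Suppose $d_{J'}(S)>\Lambda/2$. Then each inner component is met by hyperedges of $\delta_{J'}(S)$ of total weight above $\Lambda/4$. The number of their unmarked copies is Poisson with mean at least $(k-h)/4$. So, except with negligible probability:
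$$\text{if }d_{J'}(S)>\Lambda/2,\text{ each inner component meets at least }k/8\text{ copies of non-wide hyperedges crossing }S.\tag{13}$$

**The flow covers almost all of the relevant boundary.** Except with negligible probability, some seed lies in $S$. Let $u$ be the first one. With probability at least $1-1/h$, none of its terminals lies in $S$.

By (10), contracting the complement of $S$ in $J$ gives a hypergraph in which $S$ is a minimum cut. Lemma 4 then gives, except with negligible probability,
$$d_G(S)<2k,\qquad d_G(S)-d_G(A)\le2\varepsilon k\quad\text{for all nonempty }A\subseteq S.$$
In particular, $u$ is not discarded.

Put $S^+=S\cup Z$ and $S^-=S\setminus Z$. Since $u\in S\cap Z$, submodularity gives
$$d_G(S^+)\le d_G(Z)+d_G(S)-d_G(S\cap Z)\le f+2\varepsilon k.$$
The set $S^+$ contains no terminal, so every flow path crosses it. On each path, take the segment from its unique copy crossing $Z$ to its first copy crossing $S^+$, inclusive. This is well defined, because the copies before the crossing of $Z$ lie inside $Z$. Let $F$ be the set of all copies on these segments.

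A copy strictly between the ends of a segment lies inside $S^+$ and is disjoint from $Z$, so it is inner. By (12), the union of the sets $R(e)$ along a segment has volume at most $\beta+2\beta+2\beta$. Each segment is therefore contained in the run chosen in Step 4, and
$$X\supseteq Z\cup\bigcup_{e\in F}R(e).\tag{14}$$

The set $F$ contains all of $\delta_G(Z)$ and $f$ copies of $\delta_G(S^+)$. Since $\delta_G(S^-)\subseteq\delta_G(Z)\cup\delta_G(S^+)$, we get
$$|\delta_G(S^-)\setminus F|\le2\varepsilon k.\tag{15}$$
The set in (15) is determined by $G$, the seed and its terminals, without reference to the marks. So with probability at least $1-2\varepsilon h$,
$$\text{every marked copy crossing }S^-\text{ lies in }F.\tag{16}$$

**Conclusion.** Assume all the events above, and suppose $d_{J'}(S)>\Lambda/2$. Since $Z\subseteq X$, it suffices to show that every $v\in S^-$ lies in $X$. Let $\Pi$ be the piece to which $v$ is assigned, and let $C$ be its cell.

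Suppose first that $\Pi$ contains a copy $e$ crossing $S^-$. Then $e\in F$ by (16), and $e$ is not overloaded by (11). So $C\subseteq R(e)$, and $v\in X$ by (14).

Otherwise all vertices and copies of $\Pi$ lie inside $S^-$. Then $\operatorname{vol}(C)\le\nu$, so $\Pi$ is a whole tree of the spanning forest. All marked inner copies are active, so $C$ is an inner component. By (13), it meets at least $k/8$ copies of non-wide hyperedges crossing $S$. These copies all cross $S^-$. Since $k/8>2\varepsilon k$, by (15) one of them, say $e$, lies in $F$. Again $C\subseteq R(e)\subseteq X$.

The failure probabilities sum to $O(L^{-2})$. ∎

## 5. Proofs of Theorem 1 and Corollary 2

Run Proposition 10. For each output pair $(u,X)$ with $u\ne z$, contract $(V\setminus X)\cup\{z\}$ in the original hypergraph $H$ to a vertex $t$, and discard singleton hyperedges. The result has size $O(\operatorname{vol}X)$. It can be built in that time by counting, for each hyperedge incident to $X\setminus\{z\}$, its vertices in that set.

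Apply Proposition 8 to each contracted hypergraph with $s=u$, and return the best cut found. Every cut found corresponds to a cut of $H$ of the same value. If $u\in S\subseteq X$, then $S$ is a minimum cut of the contracted hypergraph and separates $u$ from $t$. So the algorithm succeeds with probability $1-O(1/L)$, in expected time $\tilde O(p)$.

Abort a run that exceeds ten times the bound on its expected time. A run still succeeds with probability at least $1/2$. Taking the best of $O(\log p)$ independent runs reduces the failure probability to $p^{-a}$, for any fixed $a$. This proves Theorem 1. ∎

For Corollary 2, use [CX] to compute in time $O(p)$ an integer $K$ with $\lambda<K=O(\lambda)$, and then the hypergraph $H'$ of size $O(\lambda n)$. It has the same minimum cuts as $H$. Apply Theorem 1 to $H'$. ∎

## 6. The deterministic algorithm

We maintain a terminal set $U=\{u_1,\dots,u_q\}$, in an arbitrary order. A cut *splits* $U$ if both of its sides contain a terminal. Write $d=d_H$ and define
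$$c_i=\min\{d(X):X\subseteq V,\ X\cap U=\{u_1,\dots,u_i\}\}\qquad(0\le i\le q),$$
$$U^+=\{u_i:c_i>c_{i-1}\},\qquad U^-=\{u_i:c_i<c_{i-1}\}.$$
The sets $U^+$ and $U^-$ are disjoint, so one of them has at most $|U|/2$ elements.

**Lemma 12.** Suppose some minimum cut splits $U$, and no minimum cut has exactly one terminal on a side. Then every minimum cut that splits $U$ splits both $U^+$ and $U^-$.

*Proof.* Let $Y$ be either side of a minimum cut splitting $U$. We show that $Y$ meets both $U^+$ and $U^-$.

Choose an inclusion-minimal minimum cut $S\subseteq Y$ that meets $U$. It contains at least two terminals. Every proper subset of $S$ that meets $U$ has value above $\lambda$.

Consider any $X$ containing exactly one terminal of $S$. Then $S\setminus X$ is a proper subset of $S$ that meets $U$, so $d(S\setminus X)>d(S)$. The second inequality of (1) gives
$$d(X\setminus S)<d(X).\tag{17}$$

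Let $u_a$ and $u_b$ be the first and last terminals in $S$.

- Take $X$ attaining $c_a$. The terminals of $X\setminus S$ are $u_1,\dots,u_{a-1}$, so (17) gives $c_{a-1}<c_a$. Thus $u_a\in U^+$.
- Take $X$ to be the complement of a set attaining $c_{b-1}$. The terminals of $X\setminus S$ are $u_{b+1},\dots,u_q$, so (17) and symmetry give $c_b<c_{b-1}$. Thus $u_b\in U^-$. ∎

*Proof of Theorem 3.* Start with $U=V$. While $|U|\ge2$, perform the two steps below. Return the best cut recorded.

Independent flow instances can be solved in one call by identifying their sources and identifying their sinks. We do this whenever their free vertex sets are disjoint, so that their total size is $O(p)$.

**Step A: isolating cuts** [LP, CQ, MN21]. Give the terminals distinct binary labels of length $\lceil\log_2q\rceil$. For each bit, compute a cheapest cut separating the terminals according to that bit. For $u\in U$, let $K_u$ be the intersection of the sides containing $u$. The sets $K_u$ are disjoint, so one further call finds, for every $u$, a cheapest set that contains $u$ and lies in $K_u$. Record these cuts.

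Suppose a minimum cut $Y$ has $Y\cap U=\{u\}$. Let $X$ be the side containing $u$ of one of the bit cuts. Then $X\cup Y$ has the same terminals as $X$, so $d(X\cap Y)\le d(Y)$ by (1). Repeating this for every bit shows that $Y\cap K_u$ is a minimum cut. So Step A records a minimum cut in this case.

**Step B: halving.** Compute all the $c_i$, and replace $U$ by the smaller of $U^+$ and $U^-$.

We have $c_0=c_q=0$. To compute the other values, find a set $X$ attaining $c_i$ for the middle index $i$. Let $Y$ attain $c_j$.

- If $j<i$, then $d(X\cup Y)\ge c_i$, so $X\cap Y$ attains $c_j$ by (1).
- If $j>i$, then $X\cup Y$ attains $c_j$ in the same way.

We may therefore compute the smaller indices with $V\setminus X$ contracted into the sink, and the larger indices with $X$ contracted into the source. These restrictions have disjoint free vertices. Recursing, and keeping track of offsets, takes $O(\log n)$ levels with one flow call per level.

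**Correctness and cost.** Initially a minimum cut splits $U$. By Lemma 12, this remains true until Step A records a minimum cut. Since $|U|$ at least halves in each iteration, that happens within $O(\log n)$ iterations.

In total there are $O(\log^2n)$ flow calls on networks with $O(p)$ arcs, and $O(p)$ other work per call. Infinite capacities can be replaced by $W+1$. Maximum flow with $m$ arcs and polynomially bounded integer capacities can be computed deterministically in time $m^{1+o(1)}$ [BCK+], which gives the last assertion. ∎
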